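\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb}
\newtheorem{thmintro}{Theorem}
\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zhat}{\hat{\mathbb{Z}}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\et}{{\text{\'et}}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\pagestyle{plain}
\title{\'Etale homotopy types of subvarieties of semiabelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Over a finitely generated field of characteristic $0$, a smooth locally closed subvariety of a semiabelian variety, whose closure has finite stabilizer, is determined by its \'etale homotopy type among all smooth varieties of its dimension. For curves, the proof gives Grothendieck's anabelian conjecture for the metabelian quotient of the fundamental group.
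\end{abstract}
\maketitle

\section{Introduction}

In the $\mathbb{A}^1$-homotopy category, $\proj^1-\{0,1,\infty\}$ and $\G_m\vee\G_m$ have the same simplicial suspension. Wickelgren \cite{W} proved that over $\Q$ the Galois action on the \'etale fundamental group keeps this equivalence from desuspending. The computations of Anderson, Coleman and Ihara on which she relies take place in the metabelian quotient of that group. Her purity argument applies to the complement of any finite nonempty set of rational points in $\proj^1$, so suspension forgets where the points are. This paper asks how much of a variety the unstable \'etale homotopy type retains, and how small a part of that type suffices.

For hyperbolic curves, the whole fundamental group suffices. This is Grothendieck's conjecture, proved by Nakamura, Tamagawa \cite{Tamagawa} and Mochizuki \cite{Mochizuki}. Versions for the $m$-step solvable quotient are due to Nakamura \cite{Nakamura}, Mochizuki \cite[\S 18]{Mochizuki} and Yamaguchi \cite{Yamaguchi}. As far as we know, the case $m=2$ has been established only in genus $0$, and Mochizuki's theorem for general curves needs $m\geq 5$. In higher dimension, Schmidt and Stix \cite{SS} showed that smooth locally closed subvarieties of products of hyperbolic curves are distinguished from one another by their \'etale homotopy types. Their proof rests on Mochizuki's theorem, and so needs many maps to curves.

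Here are our results. Let $k$ be a finitely generated extension of $\Q$, with absolute Galois group $G_k$. A $k$-variety will be smooth, separated and geometrically connected. Call $X$ \emph{Albanese hyperbolic} if $X_{\kbar}$ has an immersion into a semiabelian variety such that the closure of the image is stable under only finitely many translations.

\begin{thmintro}\label{Intro_homotopy}
Let $X$ and $Y$ be $k$-varieties with $\dim Y\leq\dim X$. Suppose that $X_{\kbar}$, or a connected finite \'etale cover of it, is Albanese hyperbolic. If the \'etale homotopy types $X_{\et}$ and $Y_{\et}$ are equivalent over $k$, then $X$ and $Y$ are isomorphic over $k$.
\end{thmintro}

A condition on dimension is forced by $Y=X\times\mathbb{A}^1$. It can be dropped if both varieties satisfy the hypothesis made on $X$, or if both are proper. The theorem applies to the varieties of \cite{SS}. It also applies to every smooth closed subvariety of general type of an abelian variety, and to the complement of $n+2$ or more hyperplanes in general position in $\proj^n$. A smooth ample divisor in an abelian variety of dimension at least $3$ has abelian geometric fundamental group, as do these complements when $n\geq2$. Such varieties have no nonconstant map to a hyperbolic curve.

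Let $\pi_1^{(m)}(X)$ be the quotient of $\pi_1(X)$ by the $m$th closed derived subgroup of $\pi_1(X_{\kbar})$. Thus $\pi_1^{(1)}$ is geometrically abelian and $\pi_1^{(2)}$ is geometrically metabelian.

\begin{thmintro}\label{Intro_metabelian}
Let $X$ be a hyperbolic curve over $k$, proper or affine, let $Y$ be a smooth curve, and let $m\geq1$. If $X_{\kbar}$ is a once-punctured elliptic curve, assume $m\geq 2$. For every isomorphism $\pi_1^{(m+1)}(Y)\to\pi_1^{(m+1)}(X)$ over $G_k$, the resulting isomorphism $\pi_1^{(m)}(Y)\to\pi_1^{(m)}(X)$ is induced by a unique $k$-isomorphism $Y\to X$.
\end{thmintro}

Two steps cannot be lowered to one, since $\pi_1^{(1)}$ of the complement of $r$ rational points in $\proj^1$ depends only on $r$. For the curves allowed when $m=1$, the theorem says that an isomorphism on first homology, such as one coming from an equivalence of suspensions, comes from an isomorphism of curves exactly when it lifts to the metabelian quotients over $G_k$. We treat only isomorphisms and profinite groups, whereas \cite{Mochizuki} also covers open homomorphisms, pro-$p$ groups and $p$-adic fields.

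The two theorems are proved as Theorems \ref{homotopy} and \ref{metabelian}. Both follow from Theorem \ref{main}, which uses only the Galois action on the cohomology of abelian covers. No earlier anabelian theorem is needed. In Section \ref{Sec_points}, the trace formula and Fourier inversion give a bijection between the points of $X$ and $Y$ over finite fields, which extends to an affine bijection of Albanese varieties. Detecting points by the trace formula is Tamagawa's idea, and Fourier inversion is used in this way for curves by Booher and Voloch \cite{BV}. The main step, in Section \ref{Sec_algebraic}, is to show that these bijections are the reductions of one morphism. The analogous problem for an abstract group with a marked subvariety was posed in \cite{BKT} and studied with model theory by Zilber \cite{Zilber} and by Castle and Hasson \cite{CH}. We borrow their use of definable sets, but replace the model theory by Kummer theory and the Manin--Mumford theorem.

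\section{Equivariant cohomology of abelian covers}\label{Sec_prelim}

Write $\Delta_X=\pi_1(X_{\kbar})$. Homomorphisms between extensions of $G_k$ are continuous and commute with the projections to $G_k$. A morphism \emph{induces} such a homomorphism if it does so up to conjugation by an element of the geometric part. A \emph{subvariety} of a semiabelian variety is an integral closed subscheme over $\kbar$, possibly singular.

\subsection{Albanese torsors}
For a semiabelian variety $S$, put $T(S)=\varprojlim S[N](\kbar)$. Let $a_X:X\to P_X$ be the universal morphism from $X$ to a torsor under a semiabelian variety, and call the latter $S_X$; see \cite{Wittenberg}. Differences of points of $a_X(X)$ generate $S_X$, and $a_X$ identifies $T(S_X)$ with $\Delta_X^{\ab}$ modulo torsion \cite{Iitaka}. Put $\Pi_X=\pi_1(P_X)$. This extension of $G_k$ by $T(S_X)$ is a quotient of $\pi_1(X)$, and it equals $\pi_1^{(1)}(X)$ for a curve.

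\begin{lm}\label{AH}
If $X$ is Albanese hyperbolic, then $a_X$ is an immersion and the closure of its image has finite stabilizer. A hyperbolic curve is Albanese hyperbolic unless it is geometrically a once-punctured elliptic curve.
\end{lm}

\begin{proof}
Work over $\kbar$. The given immersion factors as $h\circ a_X$, so $a_X$ is an immersion. Let $C$ be a connected subgroup stabilizing the closure $\overline X$ of $a_X(X)$. Its image under the linear part of $h$ stabilizes the closure of $h(\overline X)$, and so is trivial. Since $h$ is generically finite on $\overline X$, we get $C=0$.

For a hyperbolic curve of genus $g$ with $r$ punctures, $a_X$ is an immersion and $\dim S_X=g+\max(r-1,0)$. This is at least $2$ unless $(g,r)=(1,1)$. A curve with infinite stabilizer is a coset, and cannot generate a group of dimension $2$ or more.
\end{proof}

\subsection{Kummer classes}
We have $\pi_1(S)=T(S)\rtimes G_k$, and the section attached to $x\in S(k)$ is $g\mapsto(\kappa_x(g),g)$, where $\kappa_x$ is the Kummer cocycle. Let $R$ be a normal finitely generated ring with fraction field $k$, over which $S$ spreads out to an extension of an abelian scheme by a torus. The group $S(R)$ is finitely generated, by the Mordell--Weil and unit theorems. Since multiplication by $N$ is finite, $S(k)/S(R)$ is torsion free. Hence
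\begin{equation}\label{Kummer}
S(R)\otimes\Zhat\longrightarrow \rH^1(k,T(S))\quad\text{is injective.}
\end{equation}
Every finite subset of $S(k)$ lies in some such $S(R)$. Note also that the torsion subgroup of $S(k)$ is finite, so $T(S)^{G_k}=0$.

\begin{lm}\label{descent}
A morphism $P_X\to P_Y$ is determined by the map $\Pi_X\to\Pi_Y$ it induces. If a homomorphism $\alpha:\Pi_X\to\Pi_Y$ is induced by a morphism after a finite extension of $k$, then it is induced by a morphism over $k$.
\end{lm}

\begin{proof}
For the first claim we may choose origins. A morphism is then $x\mapsto Ax+\beta$ with $A$ a homomorphism, and it induces $(t,g)\mapsto(At+\kappa_\beta(g),g)$. This determines $A$, and by \eqref{Kummer} it determines $\beta$.

Let $F$ induce $\alpha$ over a finite Galois extension $L$. The Galois conjugates of $F$ also do so. They therefore equal $F$, and $F$ descends. The difference between $F_*$ and $\alpha$ is a class in $\rH^1(k,T(S_Y))$ that vanishes over $L$. It is zero because $T(S_Y)^{G_L}=0$.
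\end{proof}

The next lemma is a well-known consequence of Faltings' theorem.

\begin{lm}\label{Tate}
If $S$ and $S'$ have split toric parts, then
$$\Hom(S,S')\otimes\Zhat=\Hom_{G_k}(T(S),T(S')).$$
\end{lm}

\begin{proof}
Let $S$ be an extension of the abelian variety $B$ by $\G_m^r$, and $S'$ an extension of $B'$ by $\G_m^{r'}$. Then $\Hom(S,S')$ is the kernel of the map
$$\Hom(\G_m^r,\G_m^{r'})\oplus\Hom(B,B')\longrightarrow\operatorname{Ext}(B,\G_m^{r'})=B^\vee(k)^{r'}$$
that compares the extension classes. By weights, an equivariant map $T(S)\to T(S')$ preserves the toric parts, and is determined by its effect on these and on the abelian quotients. By Faltings' theorem \cite[VI]{FW}, it gives an element of the source tensored with $\Zhat$. The image of this element in $\rH^1(k,T(B^\vee))^{r'}$ compares the extension classes of the Tate modules, so it vanishes. Now use \eqref{Kummer} and the flatness of $\Zhat$.
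\end{proof}

For abelian varieties, the following argument is that of Stoll \cite[\S 3]{Stoll}. The semiabelian case needs an extra step, because a nontorsion point can become infinitely divisible over the field of torsion points \cite{JR}.

\begin{lm}\label{covering}
Let $S$ have split toric part, put $T=T(S)$, and let $c_1,\dots,c_e:G_k\to T$ be continuous cocycles. Suppose that for each $g\in G_k$ there is an $i$ with $c_i(g)\in(g-1)T$. Then some $c_i$ is cohomologous to the Kummer cocycle of a torsion point of $S(k)$.
\end{lm}

\begin{proof}
The torsion in $\rH^1(k,T\otimes\Z_p)$ consists of the Kummer classes of $S(k)[p^\infty]$, which is zero for almost all $p$. So if the conclusion fails, the class of each $c_i$ has a $p$-adic component of infinite order for some $p=p_i$. The hypothesis is preserved when $c_i$ is replaced by this component, by a nonzero multiple, or by a cohomologous cocycle. Write $0\to T_2\to T\to T_1\to0$ for the toric part and the abelian quotient. After such replacements, each $c_i$ is of one of two types.
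\begin{enumerate}
\item Its image $\overline c_i$ has infinite order in $\rH^1(k,T_1)$.
\item It takes values in $T_2$ and has infinite order in $\rH^1(k,T_2)$.
\end{enumerate}

Let $K$ be the kernel of the action on $T_1\oplus T_2$, and $K'\subset K$ the kernel of the action on $T$. By a theorem of Serre \cite[Th\'eor\`eme 3]{Wintenberger}, there is $n\geq1$ such that the image of $G_k$ in $\operatorname{Aut}T_1$ contains the $n$th powers of all scalars in $\Zhat^*$. (The theorem is stated over number fields, and follows over $k$ by specialization.) By the Weil pairing, or the openness of the cyclotomic character if $T_1=0$, we obtain $h\in G_k$ acting on $T_j$ by $u^j$, where no component of $u\in\Zhat^*$ is a root of unity.

Since $h$ is central in $G_k/K$, the group $\rH^1(G_k/K,T_j)$ is killed by $u^j-1$. Thus $\overline c_i|_K$ is a nonzero homomorphism in type (1), and $c_i|_K$ is one in type (2). In type (2), even $c_i|_{K'}$ is nonzero. Indeed, $K/K'$ embeds in $\Hom(T_1,T_2)$, so conjugation by $h$ acts on it by $u$, whereas $c_i(hgh^{-1})=u^2c_i(g)$ for $g\in K$.

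A nonzero continuous homomorphism from a profinite group to a torsion free group has nowhere dense kernel. So there are $g'\in K'$ and $N\geq1$ with $c_i(g')\notin NT$ for all $i$ of type (2). The $g\in K$ that act trivially on $T/NT$ and satisfy $c_i(g)\notin NT$ for these $i$ therefore form a nonempty open subset of $K$. It contains a $g$ with $\overline c_i(g)\neq0$ for all $i$ of type (1). For this $g$, the subgroup $(g-1)T\subset T_2\cap NT$ contains none of the $c_i(g)$, a contradiction.
\end{proof}

\subsection{Cohomological isomorphisms}
Fix a prime $\ell$. For a finite extension $L$ of $k$, a character $\chi:\Pi_{X_L}\to\overline\Q_\ell^*$ of finite order and $g\in G_L$, put
$$\tau_X(g,\chi)=\sum_i(-1)^i\tr\bigl(g\mid\rH^i(X_{\kbar},\chi)\bigr).$$
Call an isomorphism $\alpha:\Pi_X\to\Pi_Y$ \emph{cohomological} if $\tau_X(g,\chi\circ\alpha)=\tau_Y(g,\chi)$ for all $L$, all $g\in G_L$ and all finite order characters $\chi$ of $\Pi_{Y_L}$. The inverse of such an isomorphism is again cohomological.

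By an \emph{equivalence over $k$} between $X_{\et}$ and $Y_{\et}$, we mean an isomorphism in the homotopy category of pointed pro-spaces whose effect on $\pi_1$ commutes with the projections to $G_k$. An unpointed isomorphism over $(\Spec k)_{\et}$ can be given such a pointing \cite[\S 2]{SS}.

\begin{pr}\label{sources}
\begin{enumerate}
\item An equivalence $X_{\et}\to Y_{\et}$ over $k$ induces a cohomological isomorphism $\Pi_X\to\Pi_Y$. The same holds for corresponding connected finite \'etale covers of $X$ and $Y$, over their field of constants.
\item If $X$ and $Y$ are curves with $\Delta_X^{\ab}\neq0$, then an isomorphism $\pi_1^{(2)}(X)\to\pi_1^{(2)}(Y)$ induces a cohomological isomorphism $\Pi_X\to\Pi_Y$.
\end{enumerate}
\end{pr}

\begin{proof}
(1) An equivalence identifies cohomology with coefficients in finite local systems, functorially in the local system. For a finite local system $M$ on $X_L$, the group $\rH^i(X_{\kbar},M)$ is the colimit, over finite Galois extensions $L'/L$, of the cohomology of $X$ with coefficients in the direct image of $M|_{X_{L'}}$. The action of $G_L$ comes from automorphisms of these direct images. Hence the $G_L$-modules $\rH^i(X_{\kbar},M)$ are preserved, and we pass to the $\ell$-adic limit. The same description applies to covers.

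(2) If $\Delta_X$ acts on a finite module $M$ through $\Delta_X^{\ab}$, then a $1$-cocycle with values in $M$ is a homomorphism on the commutator subgroup. So $\rH^0$ and $\rH^1$ can be computed on the metabelian quotient, and are preserved with their Galois action. The integer $\dim\rH^1(X_{\kbar},\chi)-\dim\rH^0(X_{\kbar},\chi)$ is independent of $\chi$ exactly when $X$ is affine. Thus $X$ and $Y$ are both affine or both proper. In the first case $\rH^2=0$. In the second, $\rH^2(X_{\kbar},\chi)=\rH^0(X_{\kbar},\chi^{-1})^\vee(-1)$, and likewise for $Y$.
\end{proof}

\section{Bijections on points over finite fields}\label{Sec_points}

Let $\alpha:\Pi_X\to\Pi_Y$ be a cohomological isomorphism. We want to show that it is induced by a morphism, so by Lemma \ref{descent} we may enlarge $k$. Assume then that $X$ and $Y$ have rational points, and that $S=S_X$ and $S'=S_Y$ have split toric parts. Identify $P_X=S$ and $P_Y=S'$, and put $T=T(S)$ and $T'=T(S')$. Then
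$$\alpha(t,g)=(At+b(g),g)$$
for a cocycle $b:G_k\to T'$ and an equivariant isomorphism $A:T\to T'$. By Lemma \ref{Tate}, $A\in\Hom(S,S')\otimes\Zhat$ and $A^{-1}\in\Hom(S',S)\otimes\Zhat$.

Choose a regular finitely generated ring $R$ with fraction field $k$ and $1/\ell\in R$, over which the following spread out:
\begin{itemize}
\item $S$ and $S'$, as extensions of abelian schemes by split tori, and the homomorphisms between them;
\item $X$ and $Y$, as complements of relative normal crossings divisors in smooth proper schemes, and the maps $a_X$ and $a_Y$.
\end{itemize}
A \emph{place} $w$ is a maximal ideal of the integral closure of $R$ in $\kbar$. Its residue field $\F_w$ is an algebraic closure of the finite field $\F_q=R/(w\cap R)$. Let $\varphi$ be the $q$-power Frobenius, and choose $\sigma_w\in G_k$ fixing $w$ and inducing $\varphi$.

\emph{Almost all} places means all those not containing some fixed nonzero element of $R$. A constructible set $D$ over $\kbar$ has a reduction at almost all places, whose set of $\F_w$-points we call $D_w$. At almost all places, reduction commutes with Boolean operations, with images, and with loci defined by the dimension of fibers \cite[\S 9]{EGA}.

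Put $T_w=\varprojlim S[N](\F_w)$. Reduction gives a surjection $T\to T_w$, which is bijective on the prime-to-$q$ part and carries $\sigma_w$ to $\varphi$. We have $S(\F_w)=(T_w\otimes\Q)/T_w$, and $\varphi^n-1$ is invertible on $T_w\otimes\Q$. Applying $\varphi^n-1$ to a lift of a point gives the Kummer isomorphism
\begin{equation}\label{Lang}
S(\F_{q^n})\cong T_w/(\varphi^n-1)T_w .
\end{equation}
The same holds for $S'$. Let $b_w\in S'(\F_q)$ correspond to $b(\sigma_w)$ under \eqref{Lang}. By the cocycle relation, $b_w$ also corresponds to $b(\sigma_w^n)$ for every $n$. Since $S(\F_w)$ is a torsion group, $A$ acts on it, and we get a bijection
$$F_w:S(\F_w)\to S'(\F_w),\qquad F_w(x)=Ax+b_w,$$
which commutes with $\varphi$.

\begin{pr}\label{count}
For every place $w$, every $n\geq1$ and every $x\in S(\F_{q^n})$,
$$q^{-n\dim X}\,\#\,a_X^{-1}(x)(\F_{q^n})=q^{-n\dim Y}\,\#\,a_Y^{-1}(F_w(x))(\F_{q^n}).$$
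In particular, $F_w$ maps $a_X(X)_w$ onto $a_Y(Y)_w$ for almost all $w$.
\end{pr}

\begin{proof}
Let $\psi$ be a character of $S'(\F_{q^n})$, of order $N$. By \eqref{Lang} we may view it as a character of $T'$. Its stabilizer is an open subgroup $G_L$, which contains $\sigma_w^n$. Let $\chi$ be the character $(t,g)\mapsto\psi(t)$ of $T'\rtimes G_L$.

Let $R_n$ be the unramified extension of degree $n$ of the henselization of $R$ at $w\cap R$. Over $R_n$, the character $\psi$ defines a homomorphism from the finite flat group scheme $S'[N]$, through its \'etale quotient, to a constant cyclic group. Push out the isogeny $N:S'\to S'$ along it. The result is a finite \'etale cover of $S'_{R_n}$, even if $N$ is not prime to $q$. It gives a lisse sheaf of rank one that is $\chi$ on the generic fiber. On its stalk at $y\in S'(\F_{q^n})$, arithmetic Frobenius acts by $\psi(y)$.

The pullback of this sheaf to $Y_{R_n}$ is tame along the boundary, since $R_n$ has generic characteristic $0$. Its compactly supported cohomology, and that of its dual, are therefore lisse over $R_n$ \cite[4.7.1]{Katz}. Poincar\'e duality and the trace formula give
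$$\tau_Y(\sigma_w^n,\chi)=q^{-n\dim Y}\sum_{y\in Y(\F_{q^n})}\psi(a_Y(y)).$$
Now $\chi\circ\alpha$ sends $(t,g)$ to $\psi(At)\psi(b(g))$. The second factor is a character of $G_L$, with value $\psi(b_w)$ at $\sigma_w^n$. So the same computation on $X$ gives
$$\tau_X(\sigma_w^n,\chi\circ\alpha)=q^{-n\dim X}\sum_{x\in X(\F_{q^n})}\psi(A\,a_X(x)+b_w).$$
These two numbers agree for all $\psi$. Fourier inversion on the finite group $S'(\F_{q^n})$ finishes the proof.
\end{proof}

\section{Algebraicity of the bijections}\label{Sec_algebraic}

Keep the notation of Section \ref{Sec_points}. Let $V$ be the closure of $a_X(X)$ in $S_{\kbar}$, and assume that its stabilizer is finite. We use two results on a subvariety $Z$ of a semiabelian variety.
\begin{itemize}
\item The union of the positive dimensional cosets contained in $Z$ is closed, and it is all of $Z$ only if $Z$ has infinite stabilizer \cite[Theorems 1 and 2]{Abramovich}.
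\item (Manin--Mumford.) If torsion points are Zariski dense in $Z$, then $Z$ is a coset of a connected subgroup \cite{Hindry} \cite{McQuillan}.
\end{itemize}
By the first, the points of $V$ lying on no positive dimensional coset in $V$ form a dense open subset $U$.

Call a constructible set $D\subset S_{\kbar}$ \emph{matched of degree $m$} if there is a constructible set $D'\subset S'_{\kbar}$ such that $x\mapsto Ax+mb_w$ maps $D_w$ onto $D'_w$ for almost all $w$. By Proposition \ref{count}, $a_X(X)$ is matched of degree $1$.

\begin{lm}\label{operations}
Let $D$ be matched of degree $1$, and let $m\geq1$.
\begin{enumerate}
\item For $e\geq0$, the set of points of $S$ over which the sum map $D^m\to S$ has fiber of dimension at least $e$ is matched of degree $m$.
\item If $E$ is matched of degree $m$ and $a\in S(\kbar)$ is a torsion point, then $\{x\in D: mx+a\in E\}$ is matched of degree $1$.
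\end{enumerate}
\end{lm}

\begin{proof}
(1) Applying $F_w$ in each coordinate maps the fiber of $D_w^m$ over $s$ bijectively to the fiber of $(D'_w)^m$ over $As+mb_w$. This bijection commutes with a power of $\varphi$. By the Lang--Weil estimates, the two fibers have the same dimension. So the corresponding locus for $D'$ serves as the partner.

(2) The torsion point $Aa\in S'(\kbar)$ is defined, and its formation commutes with reduction. Since $A(mx+a)+mb_w=mF_w(x)+Aa$, the partner is $\{y\in D':my+Aa\in E'\}$.
\end{proof}

Call $x\in S(\kbar)$ \emph{special} if, over some finite extension of $k$, the cocycle $A\kappa_x+b$ is cohomologous to $\kappa_y$ for a point $y\in S'(\kbar)$.

\begin{lm}\label{finite}
Every point of a finite matched set of degree $1$ is special.
\end{lm}

\begin{proof}
Let $x$ lie in such a set $D$. The partner $D'$ has finite reductions, so it is a finite set $\{y_1,\dots,y_e\}$. Let $L/k$ be a finite extension over which $x$ and the $y_i$ are rational, and put $c_i=A\kappa_x+b-\kappa_{y_i}$.

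Fix $g\in G_L$ and $N\geq1$. Choose a finite Galois extension $L_N/k$ containing $L$, such that the action on $T'/NT'$ and the $c_i$ modulo $N$ factor through $\Gal(L_N/L)$. By the Chebotarev theorem \cite{Serre}, any set consisting of almost all places contains a $w$ with $\sigma_w=g$ on $L_N$. Choose such a $w$ with $q$ prime to $N$, at which $x$ and the $y_i$ are integral and $F_w(D_w)=D'_w$. Then $F_w(x)=y_i$ in $S'(\F_q)$ for some $i$. By \eqref{Lang}, $c_i(\sigma_w)$ reduces into $(\varphi-1)T'_w$. Hence
$$c_i(g)\in(g-1)T'+NT'.$$
As $N$ runs through the factorials, some $i$ occurs infinitely often. For that $i$, compactness gives $c_i(g)\in(g-1)T'$.

By Lemma \ref{covering}, some $c_i$ is cohomologous to $\kappa_t$ for a torsion point $t$. So $A\kappa_x+b$ is cohomologous to $\kappa_{y_i+t}$.
\end{proof}

To produce finite matched sets, we cut $V$ down repeatedly. We do not know that the irreducible components of a matched set are matched, so we use a weaker notion. Call a subvariety $Z\subset V$ \emph{visible} if it meets $U$ and there is a matched set $D$ of degree $1$, with $\dim D=\dim Z$, that contains a dense open subset of $Z$. For example, $V$ is visible.

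Let $Z$ be visible of dimension $n>0$, and let $B$ be the connected subgroup generated by $Z-Z$. The closure $W_j$ of the $j$-fold sum $Z+\dots+Z$ lies in a coset of $B$, and fills it for large $j$. Since $Z$ meets $U$, it is not a coset. So there is a largest $m\geq1$ with $\dim W_m<\dim B$. Put $W=W_m$, and note that $W-W$ generates $B$. Define
$$\lambda:Z\times W\to B,\qquad\lambda(x,u)=u-mx .$$
Addition maps $Z\times W$ dominantly to a coset of $B$. So at a general point, the tangent spaces of $Z$ and $W$, translated to the origin, span $\operatorname{Lie}B$. Therefore $\lambda$ is dominant as well. Its fiber over $a$ is identified with
$$Z_a=\{x\in Z: mx+a\in W\}.$$

\begin{lm}\label{cut}
There is a dense open $B^\circ\subset B$ such that, for every torsion point $a\in B^\circ$, the set $Z_a$ is nonempty and its irreducible components are visible of dimension less than $n$.
\end{lm}

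\begin{proof}
Let $D$ be as in the definition of visibility, and put $n'=n+\dim W-\dim B<n$. Let $E$ be the set of points over which the sum map $D^m\to S$ has fiber of dimension at least $mn-\dim W$. It is matched of degree $m$ by Lemma \ref{operations}(1). It contains a dense open subset of $W$. Also $\dim E\leq\dim W$, because $\dim D^m=mn$.

The set $D_a=\{x\in D:mx+a\in E\}$ is the fiber over $a$ of the map $D\times E\to S$ given by $(x,u)\mapsto u-mx$. The source has dimension $n'+\dim B$. So the set of $a$ with $\dim D_a>n'$ has dimension less than $\dim B$, and we choose $B^\circ$ to avoid it.

The set $(Z\cap D\cap U)\times(W\cap E)$ contains a dense open subset $O$ of $Z\times W$. After shrinking $B^\circ$, each fiber of $\lambda$ over $B^\circ$ is nonempty of pure dimension $n'$, and each of its components meets $O$. So each component of $Z_a$ meets $U$ and has a dense open subset in $D_a$. For torsion $a$, the set $D_a$ is matched of degree $1$ by Lemma \ref{operations}(2).
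\end{proof}

\begin{lm}\label{enough}
Let $Z$ be visible.
\begin{enumerate}
\item $Z$ contains a special point.
\item Let $\phi:S\to S'$ be a homomorphism that is not constant on $Z$, and let $z\in S'(\kbar)$. Then $Z$ contains a special point $x$ such that $\phi(x)-z$ is not torsion.
\end{enumerate}
\end{lm}

\begin{proof}
Torsion points are dense in $B$, so (1) follows from Lemmas \ref{finite} and \ref{cut} by induction on $\dim Z$.

We prove (2) by induction as well. Suppose it fails for $Z$, and let $a\in B^\circ$ be torsion. By the inductive hypothesis, $\phi$ is constant on each component of $Z_a$. By (1), these constants differ from $z$ by torsion points. So $\phi(Z_a)-z$ is a finite set of torsion points.

Let $C$ be the closure of the image of
$$\mu:Z\times W\to B\times S',\qquad\mu(x,u)=(u-mx,\ \phi(x)-z).$$
The fibers of $\lambda$ over the torsion points of $B^\circ$ have dense union in $Z\times W$, and $\mu$ maps each of them to a finite set of torsion points. Thus torsion points are dense in $C$, and $\dim C=\dim B$. By Manin--Mumford, $C$ is a coset of a connected subgroup $H$ of dimension $\dim B$.

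Fixing $x$ and varying $u$ shows that $H$ contains $(W-W)\times0$, and hence $B\times0$. So $H=B\times0$. Then $\phi$ is constant on $Z$, a contradiction.
\end{proof}

\begin{pr}\label{algebraic}
$A$ is an isomorphism of algebraic groups $S\to S'$. Over a finite extension of $k$, the cocycle $b$ is cohomologous to $\kappa_\beta$ for a point $\beta$ of $S'$.
\end{pr}

\begin{proof}
Let $x_0\in V$ be special, and put $\mathcal H=\Hom(S,S')$. Since $V-V$ generates $S$, a nonzero $\phi\in\mathcal H$ is not constant on $V$. By Lemma \ref{enough}, there is then a special point $x$ with $\phi(x-x_0)$ of infinite order. As $\mathcal H$ is free of finite rank, there are special points $x_1,\dots,x_r$ for which the homomorphism
$$\ev:\mathcal H\to S'(\kbar)^r,\qquad\ev(\phi)=\bigl(\phi(x_i-x_0)\bigr)_i$$
is injective.

Choose a finite extension $L$ over which the $x_i$ are rational and $A\kappa_{x_i}+b$ is cohomologous to $\kappa_{y_i}$ with $y_i\in S'(L)$. Choose a normal model $R_L$ of $L$ over which all these points are integral. Put $M=S'(R_L)^r$ and $y=(y_i-y_0)_i\in M$. By \eqref{Kummer},
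$$(\ev\otimes1)(A)=y\quad\text{in }M\otimes\Zhat .$$
The finitely generated group $M/\ev(\mathcal H)$ injects into its tensor product with $\Zhat$, so $y=\ev(A_0)$ for some $A_0\in\mathcal H$. By flatness $\ev\otimes1$ is injective, so $A=A_0$. This homomorphism is bijective on Tate modules, and hence is an isomorphism. Take $\beta=y_0-Ax_0$.
\end{proof}

\section{Recovering a variety from its homotopy type}\label{Sec_recovering}

\begin{tm}\label{main}
Let $X$ and $Y$ be $k$-varieties such that the closure of $a_X(X)$ has finite stabilizer. Then every cohomological isomorphism $\alpha:\Pi_X\to\Pi_Y$ is induced by a unique isomorphism $F:P_X\to P_Y$, and $F(a_X(X))=a_Y(Y)$. Moreover:
\begin{enumerate}
\item If $X$ is Albanese hyperbolic, then $\alpha^{-1}$ is induced by a unique morphism $f:Y\to X$. It is surjective, and it is an isomorphism if $\dim Y\leq\dim X$.
\item If $a_X$ is birational onto its image and $\dim Y\leq\dim X$, then $X$ and $Y$ are birational over $k$.
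\end{enumerate}
\end{tm}

\begin{proof}
Proposition \ref{algebraic} and Lemma \ref{descent} give $F$ and its uniqueness. To compare the images we may enlarge $k$, and so assume that $F(x)=Ax+\beta$ and $b=\kappa_\beta$. Carry out Section \ref{Sec_points} over this field, with $R$ chosen so that $\beta\in S'(R)$. Then $b_w$ is the reduction of $\beta$, and $F_w$ is the reduction of $F$. By Proposition \ref{count}, the constructible sets $F(a_X(X))$ and $a_Y(Y)$ have the same reduction at almost all places, so they are equal.

In case (1), $a_X$ is an immersion by Lemma \ref{AH}. Since $Y$ is reduced, $F^{-1}\circ a_Y$ factors through a surjective morphism $f:Y\to X$. It is unique by Lemma \ref{descent}.

Suppose now that $\dim Y\leq\dim X$. In both cases $\dim a_Y(Y)=\dim X$, so $\dim Y=\dim X$. By Proposition \ref{count}, corresponding fibers of $a_X$ and $a_Y$ have the same number of points at every place. So wherever $a_X$ has a fiber with one geometric point, so does $a_Y$. In case (2), this makes $a_Y$ birational onto its image, as the characteristic is $0$. In case (1), it makes $f$ a bijective morphism to a smooth variety, and $f$ is an isomorphism by Zariski's main theorem.
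\end{proof}

To pass to covers, let $H\subset\pi_1(X)$ be an open normal subgroup. Let $X'$ be the corresponding Galois cover, viewed as a variety over its field of constants $L$. Let $\Pi_{X'/X}$ be the quotient of $\pi_1(X)$ by the kernel of $H\to\Pi_{X'}$. It is an extension of $\Gal(X'/X)$ by $\Pi_{X'}$, and it surjects onto $\Pi_X$.

\begin{lm}\label{covers}
Let $X'\to X$ and $Y'\to Y$ be such covers, with $X'$ Albanese hyperbolic and $\dim Y\leq\dim X$. Let $\gamma:\Pi_{Y'/Y}\to\Pi_{X'/X}$ be an isomorphism that restricts to a cohomological isomorphism $\Pi_{Y'}\to\Pi_{X'}$. Then $\gamma$ is induced by a unique $k$-isomorphism $Y\to X$.
\end{lm}

\begin{proof}
By Theorem \ref{main}, the restriction of $\gamma$ is induced by a unique $L$-isomorphism $f':Y'\to X'$. For $g\in\Pi_{Y'/Y}$, let $\delta_g$ be the associated deck transformation. The $L$-isomorphism $\delta_{\gamma(g)}\circ f'\circ\delta_g^{-1}$ induces the same map as $f'$, and so equals $f'$. Hence $f'$ descends to an isomorphism $f:Y\to X$.

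We can choose a representative $f_*$ that agrees with $\gamma$ on $\Pi_{Y'}$ and on $\Gal(Y'/Y)$. Then $\gamma(g)^{-1}f_*(g)$ lies in $T(S_{X'})$ and centralizes $\Pi_{X'}$. It is trivial because $T(S_{X'})^{G_L}=0$. Finally, any isomorphism inducing $\gamma$ lifts to an isomorphism $Y'\to X'$ inducing the restriction of $\gamma$, and this lift must be $f'$.
\end{proof}

\begin{tm}\label{homotopy}
Let $X$ and $Y$ be $k$-varieties with $\dim Y\leq\dim X$, and suppose that $X_{\kbar}$ has an Albanese hyperbolic connected finite \'etale cover. For every equivalence $Y_{\et}\to X_{\et}$ over $k$, there is a $k$-isomorphism $Y\to X$ inducing the same map $\Pi_Y\to\Pi_X$. It is unique if $X$ is itself Albanese hyperbolic.
\end{tm}

\begin{proof}
The given cover corresponds to an open subgroup of $\Delta_X$. This subgroup has finitely many conjugates under $\pi_1(X)$, which define Albanese hyperbolic covers $X_1,\dots,X_n$ of $X_{\kbar}$. Their intersection $\Delta'$ defines a cover that is a component of the fiber product of the $X_i$ over $X_{\kbar}$. This cover is closed in $\prod X_i$ and surjects onto each $X_i$. It therefore has an immersion into $\prod S_{X_i}$. A connected subgroup stabilizing its closure projects trivially to each factor, so the cover is Albanese hyperbolic.

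Choose an open normal subgroup $H\subset\pi_1(X)$ with $H\cap\Delta_X=\Delta'$. Apply Proposition \ref{sources}(1) and Lemma \ref{covers} to the cover defined by $H$ and the corresponding cover of $Y$. The uniqueness statement is part of Theorem \ref{main}.
\end{proof}

\begin{tm}\label{metabelian}
Let $X$ be a hyperbolic curve over $k$, let $Y$ be a smooth curve, and let $m\geq1$, with $m\geq2$ if $X_{\kbar}$ is a once-punctured elliptic curve. For every isomorphism $\gamma:\pi_1^{(m+1)}(Y)\to\pi_1^{(m+1)}(X)$, the resulting isomorphism $\pi_1^{(m)}(Y)\to\pi_1^{(m)}(X)$ is induced by a unique $k$-isomorphism $Y\to X$.
\end{tm}

\begin{proof}
Let $\Delta_X^{[j]}$ be the $j$th closed derived subgroup, with $\Delta_X^{[0]}=\Delta_X$. Consider the open normal subgroups $H\subset\pi_1(X)$ that contain $\Delta_X^{[m-1]}$ and whose cover $X'$ is not geometrically a once-punctured elliptic curve. By the assumption on $m$, all sufficiently small open normal $H$ containing $\Delta_X^{[m-1]}$ qualify. By Lemma \ref{AH}, these $X'$ are Albanese hyperbolic.

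Let $Y'$ correspond to $X'$ under $\gamma$. The second derived subgroup of $\Delta_{X'}$ contains $\Delta_X^{[m+1]}$, so $\gamma$ induces an isomorphism $\pi_1^{(2)}(Y')\to\pi_1^{(2)}(X')$. By Proposition \ref{sources}(2) and Lemma \ref{covers}, a unique $k$-isomorphism $f:Y\to X$ induces the same map $\Pi_{Y'/Y}\to\Pi_{X'/X}$ as $\gamma$. By uniqueness, $f$ does not change when $H$ is made smaller.

The groups $\Pi_{X'/X}$ have inverse limit $\pi_1^{(m)}(X)$. For each $H$, the elements of $\Delta_X$ that conjugate $f_*$ to $\gamma$ on $\Pi_{X'/X}$ form a nonempty closed set, and these sets decrease with $H$. By compactness they have a common element. So $f$ induces the given isomorphism on $\pi_1^{(m)}$.
\end{proof}

\begin{thebibliography}{EGA}

\bibitem[Ab]{Abramovich} D.~Abramovich, \emph{Subvarieties of semiabelian varieties}, Compositio Math. 90 (1994), 37--52.

\bibitem[BKT]{BKT} F.~Bogomolov, M.~Korotiaev and Y.~Tschinkel, \emph{A Torelli theorem for curves over finite fields}, Pure Appl. Math. Q. 6 (2010), 245--294.

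\bibitem[BV]{BV} J.~Booher and J.~F.~Voloch, \emph{Recovering affine curves over finite fields from $L$-functions}, Pacific J. Math. 314 (2021), 1--28.

\bibitem[CH]{CH} B.~Castle and A.~Hasson, \emph{Reconstructing abelian varieties via model theory}, preprint, 2025.

\bibitem[EGA]{EGA} A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES 28 (1966).

\bibitem[FW]{FW} G.~Faltings, G.~W\"ustholz et al., \emph{Rational points}, Aspects of Mathematics E6, Vieweg, 1984.

\bibitem[Hi]{Hindry} M.~Hindry, \emph{Autour d'une conjecture de Serge Lang}, Invent. Math. 94 (1988), 575--603.

\bibitem[Ii]{Iitaka} S.~Iitaka, \emph{Logarithmic forms of algebraic varieties}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 23 (1976), 525--544.

\bibitem[JR]{JR} O.~Jacquinot and K.~Ribet, \emph{Deficient points on extensions of abelian varieties by $\G_m$}, J. Number Theory 25 (1987), 133--151.

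\bibitem[Ka]{Katz} N.~Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).

\bibitem[Mc]{McQuillan} M.~McQuillan, \emph{Division points on semi-abelian varieties}, Invent. Math. 120 (1995), 143--159.

\bibitem[Mo]{Mochizuki} S.~Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. 138 (1999), 319--423.

\bibitem[Na]{Nakamura} H.~Nakamura, \emph{Rigidity of the arithmetic fundamental group of a punctured projective line}, J. reine angew. Math. 405 (1990), 117--130.

\bibitem[SS]{SS} A.~Schmidt and J.~Stix, \emph{Anabelian geometry with \'etale homotopy types}, Ann. of Math. 184 (2016), 817--868.

\bibitem[Se]{Serre} J.-P.~Serre, \emph{Zeta and $L$ functions}, in Arithmetical algebraic geometry, Harper and Row, 1965, 82--92.

\bibitem[St]{Stoll} M.~Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory 1 (2007), 349--391.

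\bibitem[Ta]{Tamagawa} A.~Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. 109 (1997), 135--194.

\bibitem[Wic]{W} K.~Wickelgren, \emph{Desuspensions of $S^1\wedge(\proj^1_{\Q}-\{0,1,\infty\})$}, arXiv preprint, February 2015.

\bibitem[Win]{Wintenberger} J.-P.~Wintenberger, \emph{D\'emonstration d'une conjecture de Lang dans des cas particuliers}, J. reine angew. Math. 553 (2002), 1--16.

\bibitem[Wit]{Wittenberg} O.~Wittenberg, \emph{On Albanese torsors and the elementary obstruction}, Math. Ann. 340 (2008), 805--838.

\bibitem[Ya]{Yamaguchi} N.~Yamaguchi, \emph{The geometrically $m$-step solvable Grothendieck conjecture for affine hyperbolic curves over finitely generated fields}, J. London Math. Soc. 109 (2024).

\bibitem[Zi]{Zilber} B.~Zilber, \emph{A curve and its abstract Jacobian}, Int. Math. Res. Not. (2014), 1425--1439.

\end{thebibliography}

\end{document}
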